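\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\nn}{\mathbf n}
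\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Minimal submanifolds as blow up profiles]{Asymptotically conical minimal submanifolds as blow up profiles of the hyperbolic vanishing mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an $n$-dimensional asymptotically conical minimal submanifold of Euclidean space is the blow up profile of a $C^\infty$ solution of the hyperbolic vanishing mean curvature flow, provided that it carries no Jacobi field decaying like $|x|^{-n-1}$. The dimension $n\ge2$, the codimension and the Morse index are arbitrary, and no symmetry is required. The exponent $n+1$ is optimal for solutions of the form we construct. The solution is singular at only one point of space-time, and it may leave this point along a second minimal submanifold with the same cone. In particular, every regular area-minimizing hypercone occurs as a singularity, and a smooth closed embedded membrane in $\R^{1+3}$ can pass from any positive genus to any other by concentrating Costa--Hoffman--Meeks surfaces. The main tool is a Carleman estimate which requires no information on the spectrum of the linearized operator.
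\end{abstract}

\maketitle
\tableofcontents

\noindent{\sl Keywords:} time-like minimal submanifolds, quasilinear wave systems, minimal cones, type II blow up, Carleman estimates.

\smallskip
\noindent{\sl AMS Subject Classification (2020):} 35L72, 35B44, 53A10, 53C42.

\section{Introduction}
\subsection{Setting of the problem}
A family $(\Gamma(t))$ of $n$-dimensional submanifolds of $\R^N$ moves by the hyperbolic vanishing mean curvature flow if its trace $\bigcup_t\{t\}\times\Gamma(t)$ is time-like and has zero mean curvature in the Minkowski space $\R^{1+N}$. This is a quasilinear wave system, which for $n=2$ and $N=3$ describes relativistic membranes. It is invariant under dilations, and its stationary solutions are the minimal submanifolds of $\R^N$. We ask which of these stationary solutions can be concentrated at a point, in finite time, by a smooth solution.

Small perturbations of a plane exist globally \cite{Br,Li}, and the catenoid is stable up to its unstable mode in several settings \cite{DKSW,LOS}. Strings and membranes can form singularities at which the trace becomes light-like \cite{NT,EHHS}. A singularity of another kind was found by Bahouri, Marachli and Perelman \cite{BMP}. They consider an $O(4)\times O(4)$-invariant minimal hypersurface $M\subset\R^8$ asymptotic to the Simons cone, and for irrational $\nu>1/2$ they construct invariant solutions behaving like $t^{\nu+1}M$ as $t\to0$. These solutions have finite regularity. The proof uses the reduction to a radial equation and the coercivity of the linearized operator. To our knowledge, this is the only published example of concentration for this flow.

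For semilinear wave equations, related radial constructions are due to Krieger, Schlag and Tataru \cite{KST} and Collot \cite{Co}. For the parabolic mean curvature flow, symmetric examples are constructed in \cite{Ve,SS}, and a framework for the study of more general ones is proposed in \cite{Gh}.

We shall see that such singularities require neither symmetry, nor stability, nor high dimension, and that they arise from $C^\infty$ data. The class of profiles is the following.

\begin{definition}
Let $\sigma:\Sigma\to\mathbb S^{N-1}$ be a minimal immersion of a closed, possibly disconnected, manifold of dimension $n-1\ge1$, and let $\cC$ be the cone $(r,\theta)\mapsto r\sigma(\theta)$. A minimal immersion $X:M\to\R^N$ is \emph{asymptotic to $\cC$} if the complement of a compact subset of $M$, called the end, is identified with $(R_0,\infty)\times\Sigma$ in such a way that, for some $0<\alpha<1$ and all $j,l$,
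\begin{equation}\label{AC}
\big|(y\partial_y)^j\nabla_\Sigma^l\big(X(y,\theta)-y\sigma(\theta)\big)\big|\le C_{j,l}\,y^{1-\alpha}.
\end{equation}
\end{definition}

The cone may have multiplicity, so all complete minimal surfaces of finite total curvature are included. We fix a smooth positive function $\varrho$ on $M$ which equals $y$ on the end.

Let $G\subset O(N)$ be a compact group, \emph{possibly trivial}, acting on $M$ and $\Sigma$ so that $X$, $\sigma$ and the above identification are equivariant. Our only hypothesis is:

\smallskip
\noindent{\bf(H)} \emph{For some $\eps>0$, the only $G$-invariant Jacobi field on $M$ which is $O(\varrho^{-n-1+\eps})$ is zero.}
\smallskip

\noindent This is much weaker than nondegeneracy. It allows square integrable Jacobi fields, and it places no restriction on the negative spectrum.

\subsection{Statement of the result}
For $\nu>0$ we set
\[
\lam(t)=\exp(-|t|^{-\nu}),\qquad \omega=\dot\lam/\lam,\qquad \rho=\lam\varrho .
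\]

\begin{theorem}\label{main}
Let $n\ge2$, and let $X_\pm:M_\pm\to\R^N$ be two $n$-dimensional minimal submanifolds, possibly equal, which are asymptotic to the same cone $\cC$ and satisfy {\rm(H)} for the same group $G$. For every $\nu>0$ there exist $T>0$ and a family $(\Gamma(t))_{|t|\le T}$ of closed immersed submanifolds with the following properties.
\begin{enumerate}
\item The trace of $\Gamma$ is $C^\infty$, time-like and has zero mean curvature, except at one point, located at the origin of $\R^{1+N}$. The normal velocity tends to zero at this point.
\item As $t\to0^\pm$, $\lam(t)^{-1}\Gamma(t)$ converges to $M_\pm$ smoothly on compact sets. More precisely, in a fixed ball $\Gamma(t)$ is parametrized by $\lam X_\pm+\phi$, where $\phi$ is a normal field such that, for some $\kappa>0$ and all $l$,
\begin{equation}\label{mainest}
|\nabla^l\phi|\le C_l\,\rho^{3-\kappa-l}\,\lam(|t|+\rho)^{\kappa/2}.
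\end{equation}
Here $\nabla$ refers to the metric of $\lam M_\pm$. In fact $\phi$ belongs to the class $S^{3-\kappa,\kappa}$ of Definition~\ref{defS}.
\item $\Gamma(0)$ is tangent to $\cC$ to infinite order at the origin.
\item If $X_\pm$ and $\sigma$ are embeddings, then $\Gamma(t)$ is embedded for $t\neq0$.
\end{enumerate}
\end{theorem}

Thus, unless $M_-$ is flat, the solution with the $C^\infty$ Cauchy data given at $t=-T$ has curvature of order $\exp(|t|^{-\nu})$ as $t\to0^-$. It then continues past the singularity, with $M_-$ replaced by $M_+$.

\begin{cor}\label{examples}
Theorem~\ref{main} applies to the following profiles.
\begin{enumerate}
\item[(a)] Every two-sided stable minimal hypersurface asymptotic to a cone. In particular, for every area-minimizing hypercone with an isolated singularity, there is a flow of smooth closed embedded hypersurfaces which passes through the cone from one Hardt--Simon leaf to the other.
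\item[(b)] Every complete simply connected minimal surface of finite total curvature in $\R^N$. When $N=3$, every conformal minimal immersion of a disc is a locally uniform limit of such surfaces.
\item[(c)] Alencar's hypersurface of $\R^4$ asymptotic to the Clifford cone, which has infinite Morse index, and the Ding--Yuan entire graph asymptotic to the Lawson--Osserman cone. The latter yields a smooth, compactly supported, uniformly time-like graphical solution $u:[-T,0)\times\R^4\to\R^3$ whose first derivatives stay bounded and whose second derivatives blow up.
\item[(d)] The complex hypersurface $\{F=1\}\subset\C^{n/2+1}$, where $n$ is even and $F$ is homogeneous of degree $2\le d\le n+1$ with an isolated critical point.
\end{enumerate}
\end{cor}

In $\R^3$ the cone is a plane with multiplicity, and embeddedness requires a finer construction.

\begin{theorem}\label{membranes}
Let $g_-,g_+\ge1$, and let $M_\pm\subset\R^3$ be the Costa--Hoffman--Meeks surface of genus $g_\pm$. Then {\rm(1)--(3)} in Theorem~\ref{main} hold for a family such that $\Gamma(t)$ is a closed \emph{embedded} surface of genus $g_\pm$ for $\pm t>0$. At $t=0$, three sheets touch at the origin.
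\end{theorem}

This contrasts with the parabolic flow of embedded surfaces, whose singularities have multiplicity one \cite{BK}. The exponent in (H) is not an artefact of the proof.

\begin{proposition}\label{sharp}
Assume that the Jacobi field $X^\perp$ is nonzero and is $O(\varrho^{-n-1})$. Then for no $\kappa>0$ is there a solution of the form $\lam X+\phi$ with $\phi\in S^{3-\kappa,\kappa}$. In particular, $\{F=1\}$ admits such a solution if and only if $d\le n+1$.
\end{proposition}

\begin{remark}
Our rates are faster than any power of $|t|$, so the power rates of \cite{BMP} are not recovered. We make no claim of stability. Proposition~\ref{sharp} concerns solutions of the stated form only, and we do not claim that (H) is necessary in general.
\end{remark}

\subsection{Strategy of the proof}
As in \cite{KST,BMP}, we first construct an approximate solution and then correct it. For a gluing problem without symmetry organized in a similar way, see \cite{Hi}. Both steps require different arguments from those of \cite{BMP}.

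In Sections~\ref{inner}--\ref{whole} we solve the equation to infinite order. The error is pushed away from the bubble by inverting the Jacobi operator of $M_\pm$ on growing sections; this is the only place where (H) is used. What remains is removed by solving the wave equation on the cone. High angular modes are solved from $t=0$, whereas the finitely many low modes are solved \emph{outwards from the vertex}. This treatment of the low modes is a hyperbolic version of a device of Caffarelli, Hardt and Simon \cite{CHS}. It selects the incoming radiation which drives the bubble at the prescribed rate, so that no modulation equation appears. That radiation determines the rate is a point of view taken in \cite{JLR}. Since $\lam$ is flat at $t=0$, no regularity is lost on the light cone.

In Section~\ref{proof} we correct the approximate solution. The linearized equation may have infinitely many unstable modes, with growth rates up to $1/\lam$, so energy estimates alone are of no use. We prove instead a Carleman estimate in a frame which follows the bubble. Its model is the convexity inequality of Agmon and Nirenberg \cite{AN} for $\partial_s^2+L$, which holds for any symmetric operator $L$. The linearized equation is then solved by duality, as in \cite[Chapter VIII]{Ho1}. Theorem~\ref{membranes} is proved in Section~\ref{embedded}. The appendices contain the derivation of the equation and the proofs of Corollary~\ref{examples} and Proposition~\ref{sharp}.

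Throughout, $\chi$ is a smooth nonincreasing function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and $A\lesssim B$ means $A\le CB$. We write $M$ for either of $M_\pm$.

\section{Analysis of the stationary solution}
\subsection{Asymptotic behavior}
Fix finitely many vector fields $V_i$ spanning $TM$ at every point. On the end, we require that $V_1=y\partial_y$ and that the others be vector fields of $\Sigma$, the same for $M_+$ and $M_-$. We take $V_1$ and $\varrho$ to be $G$-invariant. Let $\cA^b$ be the space of smooth functions $U$ on $M$ such that $V^IU=O(\varrho^b)$ for every product $V^I$ of the $V_i$. Normal sections are regarded as $\R^N$-valued functions. Tensors are estimated through their components in local frames extracted from the fields $\varrho^{-1}V_i$.

Let $\Pi$ and $\Pi_\cC$ be the orthogonal projections onto the normal spaces of $M$ and $\cC$, and let $A$ be the second fundamental form of $M$. By \eqref{AC},
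\begin{equation}\label{asymp}
X-V_1X,\ X^\perp\in\cA^{1-\alpha},\qquad A\in\cA^{-1},\qquad \Pi-\Pi_\cC\in\cA^{-\alpha}\ \text{ on the end}.
\end{equation}

\subsection{Properties of the linearized operator}
The Jacobi operator of $M$ is $L=-\Delta^\perp-\cQ$, where $\cQ u=\sum_{i,j}(A_{ij}\cdot u)A_{ij}$. Its kernel consists of the Jacobi fields, and $\cQ\in\cA^{-2}$. The Jacobi operator of the cone is
\[
L_\cC=-\partial_r^2-\frac{n-1}r\,\partial_r+\frac1{r^2}L_\Sigma ,
\]
where $L_\Sigma$ is elliptic, self-adjoint and bounded below. On the end, $L\Pi-\Pi L_\cC$ acts on normal sections of $\cC$ as a combination of the $V^I$, $|I|\le2$, with coefficients in $\cA^{-2-\alpha}$.

A real number is \emph{exceptional} if it is the real part of a root of $\gamma(\gamma+n-2)=\mu$, for some eigenvalue $\mu$ of $L_\Sigma$. These numbers form a discrete set. We call $b$ \emph{admissible} if it is not exceptional and no nonzero invariant Jacobi field on $M_\pm$ is $O(\varrho^{2-n-b})$. Any non-exceptional number larger than an admissible one is admissible, and (H) says that some $b<3$ is admissible.

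\begin{lemma}\label{rightinv}
If $b$ is admissible, then $L$ has a continuous linear right inverse $L_b^{-1}:\cA^{b-2}\to\cA^b$ on invariant normal sections.
\end{lemma}

\begin{proof}
We use the theorem of Lockhart and McOwen \cite{LM}, in its H\"older version \cite[Chapter 6]{Ma}. For non-exceptional $b$, the operator $L$ is Fredholm from $C^{2,1/2}_b$ to $C^{0,1/2}_{b-2}$, where the subscript is the order of growth. Its range is the annihilator of the Jacobi fields which are $O(\varrho^{2-n-b})$, and these decay slightly faster than this rate. An invariant section has the same pairing with a Jacobi field as with its average over $G$, so it lies in the range. Take a bounded right inverse on the range, average it over $G$, and apply Schauder estimates.
\end{proof}

\section{Approximate solution in the inner region}\label{inner}
\subsection{General scheme of the construction}
Let $\cW$ be the manifold obtained from $(-1,0)\times M_-$ and $(0,1)\times M_+$ by using the coordinates $(t,r,\theta)$, $r=\lam(t)y$, on the ends and adding the slice $\{t=0,\ r>0\}$. On the ends $\rho=r$. Since $\lam$ is flat at $0$, the map $x_0=\lam X_\pm$ is smooth on $\cW$, and it equals $r\sigma$ at $t=0$.

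We write $\partial_t$ for the derivative at a fixed point of $M$, and set
\[
D=\partial_t-\omega V_1,\qquad \Lambda=\lam(|t|+\rho),\qquad \cL=\lam^{-2}L .
\]
On the ends, $D$ is the time derivative at fixed $(r,\theta)$, so it is smooth on $\cW$. From now on $\nabla$ and the norms of tensors refer to the metric of $\lam M$, and components are taken in the frames $\rho^{-1}V_i$.

\begin{definition}\label{defS}
A function belongs to $S^{b,\delta}$ if it is smooth on $\{|t|+\rho\le\tau\}\subset\cW$ for some $\tau>0$, and if there
\[
|Wf|\le C_{W,\eps}\,\rho^b\Lambda^{\delta-\eps}
\]
for every $\eps>0$ and every product $W$ of the fields $D,V_i$. We set $S^\infty=\bigcap_\delta S^{0,\delta}$.
\end{definition}

These classes decrease as $b$ or $\delta$ increases, and the indices add under multiplication. The field $D$ preserves them, and $\nabla$ lowers $b$ by one. We shall use the bounds
\begin{equation}\label{elem}
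(|t|+\rho)^{-l}\lesssim\Lambda^{-\eps},\qquad \Lambda\lesssim\lam^{1-\eps}\ \text{ if }\rho\le2t^2,\qquad \Lambda^{1+\eps}\lesssim\rho .
\end{equation}
The first two are immediate. The third follows from the second and $\lam\lesssim\rho$ when $\rho\le t^2$, and from $\Lambda\le\lam(2\sqrt\rho)$ otherwise. It implies
\begin{equation}\label{trade}
S^{b,\delta}\subset S^{b+\kappa,\delta-\kappa}\qquad(\kappa\ge0).
\end{equation}
Powers of $1/|t|$ are $O(\lam^{-\eps})$ and $\lam\le\Lambda$. Hence, for every $l$,
\begin{equation}\label{symb}
U\in\cA^b,\ \delta>0\quad\Longrightarrow\quad |t|^{-l}\lam^{b+\delta}U\in S^{b,\delta}.
\end{equation}
In particular $\cA^{-\alpha}\subset S^{-\alpha,\alpha}\subset S^{0,0}$, and \eqref{asymp} gives
\begin{equation}\label{x0}
\Pi,\ \nabla x_0\in S^{0,0},\qquad\nabla^2x_0\in S^{-1,0},\qquad Dx_0\in S^{1-\alpha,\alpha}.
\end{equation}

We look for $x=x_0+\phi$, with $\phi$ normal to $M$. Let $h_{ij}=\nabla_ix\cdot\nabla_jx$. Write $Dx=\mathsf s^i\nabla_ix+\mathsf v$ with $\mathsf v$ orthogonal to the $\nabla_ix$, and let $\pi$ be the projection onto the normal space of $M$ along the span of the $\nabla_ix$. By Appendix~\ref{deriv}, the equation is
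\begin{equation}\label{eq}
\cE(\phi):=\pi\Big(D^2x-2\mathsf s^i\nabla_iDx+\big(\mathsf s^i\mathsf s^j-(1-|\mathsf v|^2)h^{ij}\big)\nabla_i\nabla_jx\Big)=0 .
\end{equation}
Moreover, $\cE$ is unchanged if $D$ is replaced by any other vector field whose time component is $1$.

Both $\mathsf s$ and $\mathsf v$ are linear in $Dx$. The term $-\pi h^{ij}\nabla_i\nabla_jx$ is minus the projected mean curvature of the slice, so its linearization at $\phi=0$ is $\cL$. Differentiating \eqref{eq}, we therefore obtain
\begin{equation}\label{lin}
\begin{split}
d\cE(\phi)\psi={}&\pi D^2\psi+\cL\psi+(\nabla\phi+Dx*Dx)*\nabla^2\psi+Dx*\nabla D\psi\\
&+(\nabla Dx+Dx*\nabla^2x)*D\psi\\
&+(\nabla^2\phi+\nabla\phi*\nabla^2x_0+D^2x+Dx*\nabla Dx+Dx*Dx*\nabla^2x)*\nabla\psi .
\end{split}
\end{equation}
Here $*$ denotes multilinear expressions whose coefficients are smooth functions of $(\nabla x_0,\nabla\phi)$, and $\pi-\Pi$ vanishes when $\nabla\phi=0$. Set
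\[
\cP=\Pi D^2+\cL .
\]

\begin{lemma}\label{nonlin}
If $0<\delta_0\le\alpha$, $\phi,\psi\in S^{1,\delta_0}$ and $\psi\in S^{b,\delta}$, then
\[
\cE(\phi+\psi)-\cE(\phi)-\cP\psi\in S^{b-2,\delta+\delta_0}.
\]
\end{lemma}

\begin{proof}
Apply \eqref{lin} at $\phi+s\psi$ and integrate over $0\le s\le1$. By \eqref{x0}, the second order coefficients of $d\cE-\cP$ lie in $S^{0,\delta_0}$ and the first order ones in $S^{-1,\delta_0}$.
\end{proof}

\subsection{The inner corrections}
Use $\partial_t$ in place of $D$ in \eqref{eq}. Since $\nabla^\perp_VX^\perp=-A(V,X^\top)$, we find
\begin{equation}\label{E0}
\cE(0)=\ddot\lam\,X^\perp-\lam\omega^2\,\nabla^\perp_{X^\top}X^\perp .
\end{equation}
Both sections on the right belong to $\cA^{1-\alpha}$. Fix $0<\kappa\le\alpha$ such that $3-\kappa$ is admissible. By Lemma~\ref{rightinv}, there are invariant $U_1,U_2\in\cA^{3-\kappa}$ with
\begin{equation}\label{U}
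LU_1=-X^\perp,\qquad LU_2=\nabla^\perp_{X^\top}X^\perp .
\end{equation}
The first correction is
\begin{equation}\label{phi0}
\phi_0=\lam^2\big(\ddot\lam\,U_1+\lam\omega^2U_2\big)\in S^{3-\kappa,\kappa}.
\end{equation}
It satisfies $\cL\phi_0=-\cE(0)$. Lemma~\ref{nonlin} and \eqref{trade} then give
\begin{equation}\label{err0}
\cE(\phi_0)\in S^{3-\kappa,\kappa}+S^{1-\kappa,2\kappa}\subset S^{1,\kappa}.
\end{equation}
The next lemma improves the order of vanishing of an error at the bubble.

\begin{lemma}\label{innerstep}
Let $b$ be admissible, $\delta>0$, and let $f\in S^{b-2,\delta}$ be an invariant normal section. There is an invariant normal section $\psi\in S^{b,\delta}$ such that $\cP\psi-f\in S^{b,\delta}$.
\end{lemma}

\begin{proof}
Let $f_1=\chi(\rho/t^2)f$ and $\psi=\lam^2L_b^{-1}f_1$. By \eqref{elem}, $|\partial_t^jV^If_1|\lesssim\lam^{b-2+\delta-\eps}\varrho^{b-2}$. Since $L_b^{-1}$ does not depend on $t$, we get $|\partial_t^jV^I\psi|\lesssim\lam^{\delta-\eps}\rho^b$. Hence $\psi$ extends smoothly by zero to $t=0$ and belongs to $S^{b,\delta}$. Finally,
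\[
\cP\psi-f=\Pi D^2\psi-(f-f_1).
\]
On the support of $f-f_1$ we have $\rho\ge t^2$, and so $\rho^{-2}\lesssim\Lambda^{-\eps}$.
\end{proof}

\section{Approximate solution in the remote region}\label{remote}
\subsection{The wave equation on the cone}
We define $S_\cC^{b,\delta}$ as in Definition~\ref{defS}, for normal sections of $\cC$ on $\{r>0,\ |t|+r\le\tau\}$, with $\rho=r$. In this subsection, time derivatives are taken at fixed $(r,\theta)$.

\begin{lemma}\label{cone}
For every $b$ there is $B$ with the following property. If $\delta>0$ and $f\in S_\cC^{B,\delta}$, there is $v\in S_\cC^{b,\delta}$ such that $v_{tt}+L_\cC v=f$. If $f$ is invariant, so is $v$.
\end{lemma}

\begin{proof}
Multiplication by $r^{(n-1)/2}$ shifts $b$ and $B$ by the same amount and transforms the equation into
\[
u_{tt}-u_{rr}+r^{-2}\cB u=g,\qquad \cB=L_\Sigma+\tfrac14(n-1)(n-3).
\]
It suffices to prove the statement for this equation. Fix an even positive integer $q\ge b+1$, and call an eigenvalue $\mu$ of $\cB$ \emph{low} if $\mu\le2q^2+1$. Choose $B\ge q$ such that $(B+1)(B+2)>|\mu|$ for all low $\mu$. We treat separately the low modes of $g$ and their orthogonal complement. The solutions below are canonical, hence invariant.

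\smallskip\noindent\emph{Low modes.} For each of them we solve
\[
u(t,r)=\frac12\int_0^r\int_{|t'-t|\le r-r'}\big(\mu\,r'^{-2}u-g\big)(t',r')\,dt'\,dr' .
\]
On the domain of integration, $|t'|+r'\le|t|+r$. Hence, for $0<\eps<\delta$ and the norm $\sup|u|/(r^{B+2}\Lambda^{\delta-\eps})$, the linear part of the right-hand side has norm at most $|\mu|/((B+1)(B+2))<1$. We obtain a solution with $|u|\lesssim r^{B+2}\Lambda^{\delta-\eps}$. Time derivatives commute with the integral equation. The derivative $ru_r$ is estimated by differentiating it, and higher radial derivatives by using the differential equation. Thus $u\in S_\cC^{B+2,\delta}$.

\smallskip\noindent\emph{High modes.} Cut $g$ off outside a neighborhood of the origin. Let $H$ be the Friedrichs extension of $-\partial_r^2+r^{-2}\cB$ on the high modes in $L^2(dr\,d\theta)$, and solve $u_{tt}+Hu=g$ with zero Cauchy data at $t=0$.

The data of $\partial_t^ju$ are combinations of the sections $H^i\partial_t^lg(0)$, which are $O(\lam(r)^{\delta-\eps})$ with all their derivatives. So $u$ is smooth in $t$ with values in the form domain of $H$. The energy inequality in $\{|t|+r\le\tau\}$ gives
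\begin{equation}\label{conen}
\|r^{-1}\partial_t^ju(t)\|_{L^2(r\le\tau-|t|)}\lesssim\lam(\tau)^{\delta-\eps}.
\end{equation}

We now improve the power of $r$. Let $\vartheta(r)\ge0$ be a cutoff equal to $1$ near $0$, and let $w=\vartheta\max(r,r_1)^{-p}$ with $0\le p\le q$. Then
\[
\langle Hu,w^2u\rangle=\|(wu)_r\|^2+\|r^{-1}\cB^{1/2}wu\|^2-\|w_ru\|^2,\qquad w_r^2\le2p^2r^{-2}w^2+2r^{-2p}\vartheta_r^2 .
\]
Using $\cB\ge2q^2+1$ and letting $r_1\to0$, we get
\begin{equation}\label{hardy}
\|r^{-p-1}\vartheta u\|\lesssim\|r^{1-p}\vartheta Hu\|+\|r^{-p}\vartheta_ru\| .
\end{equation}

Fix a point $(t,r_*)$, and put $\tau_*=|t|+r_*$ and $\tau=(1+\eps)\tau_*$. Apply \eqref{hardy} to $\partial_t^ju$, for $p=1,3,\dots,q-1$, with $Hu=g-u_{tt}$. Use nested cutoffs which vary in the interval $[r_*+\eps\tau_*/2,\,r_*+\eps\tau_*]$. Starting from \eqref{conen}, we obtain
\[
\|r^{-q}\partial_t^ju(t)\|_{L^2(r\le r_*+\eps\tau_*/2)}\lesssim\tau_*^{-C}\lam(\tau)^{\delta-\eps}.
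\]
Interior elliptic estimates on $|r-r_*|\le\eps r_*/2$ bound each $\partial_t^jV^Iu$ at $(t,r_*)$ by $r_*^{q-1/2}$ times the right-hand side. Since $\lam(\tau)=\lam(\tau_*)^{(1+\eps)^{-\nu}}$ and $\eps$ is arbitrary, $u\in S_\cC^{b,\delta}$.
\end{proof}

\subsection{Matching with the inner region}
Let $\zeta$ be an invariant function on $M$ which is supported in $\{y\ge2R_0\}$ and equals $1$ for $y\ge3R_0$. We say that $\beta>1$ is \emph{good} if $\beta+2j$ is admissible for all integers $j\ge0$. All but countably many numbers larger than $1$ and than a given admissible number are good.

\begin{proposition}\label{linstep}
Let $\beta$ be good, $\delta>0$, and let $f\in S^{\beta-2,\delta}$ be an invariant normal section. There is an invariant normal section $\psi\in S^{\beta,\delta}$ such that $\cP\psi-f\in S^{\beta-2,\delta+\alpha}$.
\end{proposition}

\begin{proof}
Let $B\ge\beta$ be given by Lemma~\ref{cone} for $b=\beta+1$. By repeated use of Lemma~\ref{innerstep}, we may assume that $f\in S^{B,\delta}$. Solve $v_{tt}+L_\cC v=\zeta\Pi_\cC f$ with $v\in S_\cC^{\beta+1,\delta}$, and set $\psi=\zeta\Pi v$.

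The functions $1-\zeta$, $\zeta(\Pi-\Pi_\cC)$, $D(\zeta\Pi)$ and the coefficients of $\rho^2\zeta(\cL\Pi-\Pi L_\cC)$ all belong to $S^{-\alpha,\alpha}$, by \eqref{symb}. Therefore
\[
\cP\psi-f\in S^{\beta-1-\alpha,\delta+\alpha}+S^{B-\alpha,\delta+\alpha}\subset S^{\beta-2,\delta+\alpha}.\qedhere
\]
\end{proof}

\section{Approximate solution in the whole space}\label{whole}

\begin{proposition}\label{formal}
Let $\beta$ be good and $\delta,\delta_0>0$. Let $\phi_1\in S^{1,\delta_0}$ be an invariant normal section with $\cE(\phi_1)\in S^{\beta-2,\delta}$. Then there is a normal section $\phi_a\in\phi_1+S^{\beta,\delta}$ such that $\cR:=\cE(\phi_a)$ belongs to $S^\infty$ and is supported in $\{\rho\le3|t|\}$.
\end{proposition}

\begin{proof}
We may assume that $\delta_0\le\min(\alpha,\delta)$. Set $\delta_j=\delta+(j-1)\delta_0$ for $j\ge1$. Given $\phi_j$ with $\cE(\phi_j)\in S^{\beta-2,\delta_j}$, apply Proposition~\ref{linstep} to $-\cE(\phi_j)$. We obtain $\psi_j\in S^{\beta,\delta_j}$, and by Lemma~\ref{nonlin} the section $\phi_{j+1}=\phi_j+\psi_j$ satisfies $\cE(\phi_{j+1})\in S^{\beta-2,\delta_{j+1}}$. Set
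\[
\phi_\infty=\phi_1+\sum_{j\ge1}\chi\big((t^2+\rho^2)/\tau_j^2\big)\psi_j .
\]
Derivatives of the cutoffs cost at most $\Lambda^{-\eps}$, uniformly in $\tau_j$. If $\tau_j\to0$ fast enough, the $j$-th term and its derivatives of order at most $j$ are thus bounded by $2^{-j}\rho^\beta\Lambda^{\delta_j-\delta_0}$. It follows that $\phi_\infty-\phi_j\in S^{\beta,\delta_j}$ for all $j$. By Lemma~\ref{nonlin} and \eqref{trade}, $\cE(\phi_\infty)\in S^\infty$.

It remains to remove the error for $r\ge3|t|$. Let $R$ be small, and dilate the region $\{|t|\le R,\ R/8\le r\le8R\}$ by $1/R$. As $R\to0$, the dilated map $x_0+\phi_\infty$ converges in $C^\infty$ to the static cone. It solves \eqref{eq} up to an error which is $O(\lam(R)^q)$ in $C^l$, for all $q,l$.

Equation \eqref{eq} is a quasilinear wave system with scalar principal part. The classical local theory \cite[Chapter 6]{Ho2} therefore gives an exact solution $\phi_e$, with the same data as $\phi_\infty$ at $t=0$, on a domain of dependence containing $\{R\le r\le2R,\ 2|t|\le r\}$. Moreover, $\phi_e-\phi_\infty=O(\lam(R)^q)$ in $C^l$ for all $q,l$. By uniqueness these solutions agree on overlaps, so $\phi_e$ is defined in $\{2|t|\le r\}$ near the origin. We conclude by setting
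\[
\phi_a=\phi_\infty+\big(1-\chi(r/|t|-1)\big)(\phi_e-\phi_\infty).\qedhere
\]
\end{proof}

Choose a good $\beta\in(3-\kappa,3)$. By \eqref{err0}, the proposition applies to $\phi_1=\phi_0$ with $\delta=\kappa$. In view of \eqref{trade}, we obtain $\phi_a\in S^{3-\kappa,\kappa}$ with
\begin{equation}\label{phia}
\phi_a\in\phi_0+S^{3,\delta'}\quad\text{for some }\delta'>0 .
\end{equation}
On the support of $\cR$ we have $\Lambda\le\lam(4t)=\lam^{4^{-\nu}}$. Hence $\cR$ and all its derivatives are $O(\lam^q)$ for every $q$.

\section{Proof of the blow up result}\label{proof}
The aim of this section is the following statement. Neither (H) nor the group $G$ plays any further role.

\begin{proposition}\label{exact}
Let $\phi_0$ be of the form \eqref{phi0}, with $U_1,U_2\in\cA^{3-\kappa}$ for some $\kappa>0$. Let $\phi_a$ satisfy \eqref{phia} and the conclusion of Proposition~\ref{formal} on $\cR$. Then there is a normal section $\psi\in S^\infty$, supported in $\{\rho\le3|t|\}$, such that $\cE(\phi_a+\psi)=0$.
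\end{proposition}

The two signs of $t$ are independent and are exchanged by time reversal, so we assume that $t>0$.

\subsection{Key estimates}
We choose a small $\eta$, then a small $r_0$, and then a small $T\le r_0/10$. We work in $\Omega=\{0<t<T,\ \rho<r_0\}$, with the measure $d\mu=\lam^2\,dt\,dV_M$. Set
\[
Z=\partial_t-\omega\big(1-\chi(\omega\rho/\eta)\big)V_1,\qquad m=\frac{\eta\,\omega\rho}{\eta+\omega\rho},\qquad\Omega_{\rm out}=\{\omega\rho\ge\eta\}.
\]
Thus $Z=\partial_t$ outside $\Omega_{\rm out}$, and $Z=D$ where $\omega\rho\ge2\eta$. The function $m$ is comparable to $\min(\eta,\omega\rho)$.

We write $c=\cO(h)$ if $|Wc|\le C_Wh$ on $\Omega$ for every product $W$ of the fields $\omega^{-1}\partial_t$ and $V_i$, with $C_W$ \emph{independent of $\eta$}. If $h$ is a product of powers of $\omega,\rho,m$, then $h=\cO(h)$, and $c=\cO(h)$ implies $Zc=\cO(\omega h)$ and $\nabla c=\cO(h/\rho)$. Note also that $m/\rho\le\omega$.

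In what follows, $Z$ and $\nabla$ act on normal sections through the normal connection.

\begin{lemma}\label{form}
If $r_0$ and $T$ are small, depending on $\eta$, the operator $d\cE(\phi_a)$ has the form
\begin{equation}\label{P}
P=Z^2+\cL+b^i\nabla_iZ+a^{ij}\nabla_i\nabla_j+c_0Z+c^i\nabla_i+c ,
\end{equation}
where $b^i$ and $a^{ij}=a^{ji}$ are scalar, and
\begin{equation}\label{coef}
b=\cO(m),\quad a=\cO(m^2),\quad c_0=\cO(\omega),\quad c^i=\cO(\omega m),\quad c=\cO(\omega^2).
\end{equation}
\end{lemma}

\begin{proof}
Let $x=x_0+\phi_a$. By \eqref{phi0} and \eqref{phia}, $\phi_a=\cO(\omega^2\rho^3)$. By \eqref{x0}, we also have $\phi_a=\cO(\rho\Lambda^{\delta''})$ and $Dx=\cO(\Lambda^{\delta''})$ for some $\delta''>0$. Finally $x=\cO(\rho)$, so that $Zx=\cO(\omega\rho)$. We choose $r_0$ and $T$ so that $\Lambda^{\delta''}\le\eta^2$ on $\Omega$. Then
\[
\phi_a=\cO(\rho m^2),\qquad Zx=\cO(m),\qquad\nabla^2x=\cO(1/\rho).
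\]
Insert these bounds in \eqref{lin}, written with $Z$ in place of $D$. The coefficients of $\nabla^2\psi$, $\nabla Z\psi$, $Z\psi$ and $\nabla\psi$ are respectively $\cO(m^2)$, $\cO(m)$, $\cO(\omega)$ and $\cO(\omega m)$. Passing to the normal connection adds terms in which a $\nabla$ is replaced by $\cO(1/\rho)$ or a $Z$ by $\cO(\omega)$, and these satisfy \eqref{coef}. The second order part is scalar by \eqref{eq}, because $\pi$ is the identity on the normal space.
\end{proof}

We have
\begin{equation}\label{divZ}
\dv_\mu Z=2\omega+O(\omega)\mathbf 1_{\Omega_{\rm out}},\qquad [Z,\nabla]v=O(\omega|\nabla v|)+O(\omega\rho^{-1}|v|)\mathbf 1_{\Omega_{\rm out}},
\end{equation}
and $\dv_\mu Z=\cO(\omega)$. The operator $\cL$ is symmetric for $\mu$. Therefore the formal adjoint $P^*$ also has the form \eqref{P}.

The next lemma uses \eqref{coef} only for $a$, $b$, their first derivatives, and the undifferentiated lower order coefficients. It thus applies to $P^*$ as soon as $P$ satisfies \eqref{coef} with two derivatives.

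\begin{lemma}[Carleman estimate]\label{carleman}
Let $P$ be of the form \eqref{P}--\eqref{coef}, with $\eta$ small in terms of the constants in \eqref{coef}. Let $\Phi(t)$ be a function whose derivative $k=\Phi'$ satisfies
\begin{equation}\label{k}
k\ge\eta^{-2}\omega,\qquad|k'|\le\tfrac12\omega k .
\end{equation}
If $T$ is small, then
\[
\|e^\Phi u\|_{L^2(\mu)}\le\|e^\Phi Pu\|_{L^2(\mu)}\qquad\text{for all }u\in C_c^\infty(\Omega).
\]
\end{lemma}

\begin{proof}
In this proof, all implicit constants are independent of $\eta$ and $\Phi$. Let $v=e^\Phi u$ and $F=e^\Phi Pu$. Then
\begin{equation}\label{conj}
F=Z^2v-2kZv+k^2v+\cL v+b^i\nabla_iZv-kb^i\nabla_iv+a^{ij}\nabla_i\nabla_jv+R,
\end{equation}
where $|R|\lesssim\omega(|Zv|+k|v|+m|\nabla v|)$. With all integrals taken with respect to $\mu$, put
\[
I=\int k|Zv|^2,\quad J=\int\omega k^2|v|^2,\quad H=\int km^2\big(|\nabla v|^2+k^2|v|^2\big),\quad\cF=\int k^{-1}|F|^2 .
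\]
We shall repeatedly use $m\le\eta$, $\omega\le\eta^2k$ and $m/\rho\le\omega$.

\smallskip\noindent\emph{Step 1: the multiplier $km^2v$.} We have $|\nabla m|\lesssim\omega$ and $m^2\lam^{-2}|\cQ|\lesssim\omega^2$. So the terms $k^2v+\cL v$ give $H$, up to an error bounded by
\[
\int k\omega|v|\big(m|\nabla v|+\omega|v|\big)\lesssim\eta\sqrt{JH}+\eta^2J .
\]
Integrate by parts once in the terms containing $Z^2v$, $-2kZv$, $\nabla Zv$ and $\nabla^2v$. All the remaining contributions of the right-hand side of \eqref{conj} are then bounded by
\[
\int km^2\Big(|Zv|^2+|Zv|\big(m|\nabla v|+\omega|v|\big)+m^2|\nabla v|^2+km|v||\nabla v|+\omega k|v|^2\Big)\lesssim\eta^2I+\eta H .
\]
The left-hand side contributes at most $\eta\sqrt{\cF H}$. For small $\eta$, we conclude that
\begin{equation}\label{H}
H\lesssim\eta^2(I+J+\cF).
\end{equation}

\smallskip\noindent\emph{Step 2: the multiplier $-2Zv$.} On $\Omega_{\rm out}$ we have $\omega\le4km^2$ and $\rho^{-1}\le k$. The term $-2kZv$ gives $4I$. By \eqref{divZ} and \eqref{k}, the term $k^2v$ gives
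\[
\int\dv_\mu(k^2Z)\,|v|^2\ge J-C\int_{\Omega_{\rm out}}\omega k^2|v|^2\ge J-CH .
\]
For the term $\cL v$, the essential observation is that $L$ is symmetric and independent of time. Hence
\[
\int\cL v\cdot\partial_tv\,d\mu=\iint Lv\cdot\partial_tv\,dt\,dV_M=0 ,
\]
whatever the spectrum of $L$ may be. The field $Z-\partial_t$ is supported in $\Omega_{\rm out}$, and after integration by parts its contribution is bounded by
\[
\int_{\Omega_{\rm out}}\omega\big(|\nabla v|^2+\rho^{-2}|v|^2\big)\lesssim H .
\]
The terms $Z^2v$ and $b^i\nabla_iZv$ produce derivatives of $|Zv|^2$, and are bounded by $\int\omega|Zv|^2\le\eta^2I$. The term $kb^i\nabla_iv$ is bounded by $\sqrt{IH}$. Two integrations by parts and \eqref{divZ} bound the term $a^{ij}\nabla_i\nabla_jv$ by
\[
\int\omega m|\nabla v|\big(|Zv|+m|\nabla v|+\omega|v|\big)\lesssim\eta^2(I+J+H).
\]
The term $R$ is bounded by $\eta(I+J+H)$, and the left-hand side by $2\sqrt{\cF I}$. Altogether,
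\[
I+J\lesssim\sqrt{I(\cF+H)}+\eta(I+J)+H .
\]
Together with \eqref{H}, this gives $I+J\lesssim\cF$ for small $\eta$. Since $\omega$ and $k$ are large when $T$ is small, the lemma follows.
\end{proof}

We now fix $\eta$, so that Lemma~\ref{carleman} applies to the adjoint of any operator satisfying \eqref{coef}, up to two derivatives, with constants larger by $1$ than those of Lemma~\ref{form}. From now on, constants may depend on $\eta$. For a normal section $u$, set
\[
\cN_j[u](t)=\sum_{p+q\le j}\|\nabla^qZ^pu(t)\|_{L^2(\lam^2dV_M)} .
\]
Each $\cN_j[\cR]$ is $O(\lam^q)$ for all $q$. We can therefore choose a smooth nonincreasing function $K(t)\ge1$, tending to infinity as $t\to0$, so slowly that $|K'|\le\omega/4$ and $\cN_j[\cR]=O(\lam^K)$ for every $j$. Let
\[
\Phi(t)=-\int_t^1K\omega\,dt',\qquad\|u\|_j^2=\int_0^Te^{-2\Phi}\cN_j[u]^2\,dt .
\]
Then \eqref{k} holds for small $T$. Since $e^\Phi\ge\lam^K$, each $\|\cR\|_j$ is bounded as $T\to0$. Moreover, for every $C$, the function $\lam^{-C}e^{\Phi}$ is increasing near $t=0$ and tends to zero there.

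Let $\cX$ be the space of smooth normal sections on $0<t\le T$, supported in $\{\rho\le3t\}$, such that for each $j$ we have $\cN_j[u]=O(\lam^{-C}e^\Phi)$ for some $C$.

By \eqref{eq}, $\cE(\phi)$ is the sum of $Z^2\phi$, of terms in $\nabla Z\phi$ and $\nabla^2\phi$ with scalar coefficients, and of a remainder. These coefficients and the remainder depend only on the point and on $(\phi,\nabla\phi,Z\phi)$. Freezing the coefficients at $\phi_a+\xi$ and applying Taylor's formula to the rest, we obtain linear operators $P_\xi$ such that
\begin{equation}\label{Pxi}
\cE(\phi_a+\xi)=\cR+P_\xi\xi,\qquad P_0=d\cE(\phi_a).
\end{equation}
The difference $P_\xi-P_0$ contains no $Z^2$, and its second order part is scalar. Its coefficients are smooth functions of the point and of $(\xi,\nabla\xi,Z\xi)$. They vanish when $\xi=0$, and their derivatives are bounded by powers of $1/\lam$.

Let $s_0=n+4$. The Sobolev embedding costs only powers of $1/\lam$. Consequently, if $T$ is small and
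\begin{equation}\label{small}
\xi\in\cX,\qquad\cN_{s_0}[\xi]\le e^{\Phi/2}\ \text{ on }(0,T],
\end{equation}
then Lemma~\ref{carleman} applies to $P_\xi^*$. In the region $\rho\ge t$, the radial speed of propagation of $P_\xi$ is at most $2$. To estimate derivatives, we remove the large part of the potential by setting
\[
\widetilde P_\xi=P_\xi+\chi(\rho/t)\lam^{-2}\cQ .
\]
The zeroth order coefficient of $\widetilde P_\xi$ is $O(t^{-2}+\omega^2)=O(\omega^2)$.

\begin{lemma}\label{energy}
For each $s\ge s_0$ there are $C_s$ and $T_s>0$ with the following property. Let $\xi,u\in\cX$, $T'\le\min(T,T_s)$, and $\cN_s[\xi]\le e^{\Phi/2}$ on $(0,T']$. Then, for $1\le j\le s$ and $t\le T'$,
\begin{gather}
\cN_j[u](t)\le\int_0^t\lam^{-C_s}\cN_{j-1}[\widetilde P_\xi u]\,dt',\label{en1}\\
\cN_j[u](t)\le C_s\lam^{-C_s}e^{\Phi}\big(\|u\|_0+\|P_\xi u\|_{j-1}\big).\label{en2}
\end{gather}
\end{lemma}

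\begin{proof}
Let
\[
\cD[u]^2=\int\big(|Zu|^2+|\nabla u|^2-a^{ij}\nabla_iu\cdot\nabla_ju+\omega^2|u|^2\big)\lam^2dV_M .
\]
Multiplying $\widetilde P_\xi u$ by $Zu$ and using \eqref{coef} and \eqref{divZ}, we get
\begin{equation}\label{basic}
\Big|\frac d{dt}\cD[u]\Big|\le C\omega\cD[u]+C\cN_0[\widetilde P_\xi u].
\end{equation}
Since $\omega=\dot\lam/\lam$, Gronwall's lemma loses only a power of $\lam$. This proves \eqref{en1} for $j=1$.

For $j\ge2$ we commute with $Z$ only. The operator $[Z^{j-1},\widetilde P_0]$ has order $j$. Its top order coefficients are $O(\omega)$, and the others are $O(\lam^{-C})$. By the Sobolev product inequality, the commutator with $P_\xi-P_0$ is bounded in $L^2$ by $\lam^{-C}\cN_s[\xi]\cN_j[u]$, hence by $\cN_j[u]$ if $T_s$ is small.

Spatial derivatives are recovered from the equation. Integration by parts gives
\[
\|\nabla^{q+2}w\|\le C\|\nabla^q(\Delta^\perp-a^{ij}\nabla_i\nabla_j)w\|+\lam^{-C}\sum_{l\le q+1}\|\nabla^lw\|,
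\]
where $\Delta^\perp$ refers to $\lam M$ and $a$ to $P_0$. Apply this to $w=Z^{j-2-q}u$, successively for $q=0,\dots,j-2$. The terms coming from $P_\xi-P_0$ are bounded by $\lam^{-C}e^{\Phi/2}\cN_j[u]$ and can be absorbed. We obtain
\[
\cN_j[u]\le C\cD[Z^{j-1}u]+\lam^{-C}\big(\cN_{j-1}[u]+\cN_{j-2}[\widetilde P_\xi u]\big).
\]
Hence \eqref{basic}, applied to $Z^{j-1}u$, yields
\[
\frac d{dt}\cD[Z^{j-1}u]\le C\omega\cD[Z^{j-1}u]+\lam^{-C}\big(\cN_{j-1}[u]+\cN_{j-1}[\widetilde P_\xi u]\big).
\]
Also, $\cN_{j-2}[f](t)\le\int_0^t\lam^{-C}\cN_{j-1}[f]\,dt'$ for $f\in\cX$. Gronwall's lemma and induction on $j$ give \eqref{en1}.

Finally, $\cN_{j-1}[\widetilde P_\xi u]\le\cN_{j-1}[P_\xi u]+\lam^{-C}\cN_{j-1}[u]$. So \eqref{en2} follows from \eqref{en1} by induction and the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{solve}
Let $T$ be small and let $\xi$ satisfy \eqref{small}. For every $f\in\cX$ with $\|f\|_0<\infty$, there is $\psi\in\cX$ such that $P_\xi\psi=f$ and $\|\psi\|_0\le\|f\|_0$.
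\end{lemma}

\begin{proof}
By Lemma~\ref{carleman}, $|\langle f,u\rangle|\le\|f\|_0\|e^\Phi P_\xi^*u\|_{L^2(\mu)}$ for $u\in C_c^\infty(\Omega)$. The Hahn--Banach theorem gives a distributional solution $\psi'$ of $P_\xi\psi'=f$ in $\Omega$, with $\|e^{-\Phi}\psi'\|_{L^2(\Omega)}\le\|f\|_0$. It satisfies
\[
\widetilde P_\xi\psi'=g:=f+\chi(\rho/t)\lam^{-2}\cQ\psi',
\]
and $g$ is supported in $\{\rho\le3t\}$. Cut $g$ off near $t=0$, regularize it, and solve forward in time. By \eqref{en1}, these solutions converge to a solution $\psi$ of $\widetilde P_\xi\psi=g$. It is supported in $\{\rho\le3t\}$ and satisfies $\cN_1[\psi]=O(\lam^{-C}e^\Phi)$.

We claim that $\psi=\psi'$ for $\rho<r_0/2$. Let $h$ be a test section supported there, and let $z$ solve $\widetilde P_\xi^*z=h$ with $z=0$ near $t=T$. Then $z$ is supported in $\{\rho\le r_0/2+2T\}$. The estimate \eqref{basic} for the adjoint shows that $\cN_1[z]=O(\lam^{-C})$. Test the equation $\widetilde P_\xi(\psi-\psi')=0$ against $(1-\chi(t/t_1))z$ and let $t_1\to0$. The commutator term tends to zero, because $\lam^{-C}(\psi-\psi')\in L^2$ for all $C$. Thus $\langle\psi-\psi',h\rangle=0$, which proves the claim.

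It follows that $g=f+\chi(\rho/t)\lam^{-2}\cQ\psi$. Hence $P_\xi\psi=f$ and $\|\psi\|_0\le\|f\|_0$.

It remains to prove regularity. Since $\xi\in\cX$, the hypothesis of Lemma~\ref{energy} holds near $t=0$ for every $s$. Away from $t=0$, the coefficients are smooth on a compact set. So a bound $\cN_j[\psi]=O(\lam^{-C}e^\Phi)$ implies a bound of the same type for $\cN_j[g]$, and then for $\cN_{j+1}[\psi]$ by \eqref{en1}. Therefore $\psi\in\cX$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Proposition~\ref{exact}]
Take $T\le T_{s_0}$ so small that $\|\cR\|_0\le1$. Let $\psi_0=0$ and $f_0=-\cR$. Given $\psi_q$ and $f_q$, use Lemma~\ref{solve} to find $d_q$ with $P_{\psi_q}d_q=f_q$ and $\|d_q\|_0\le\|f_q\|_0$. Then set
\[
\psi_{q+1}=\psi_q+d_q,\qquad f_{q+1}=-(P_{\psi_{q+1}}-P_{\psi_q})\psi_{q+1}.
\]
By construction, $P_{\psi_q}\psi_{q+1}=-\cR$. We prove by induction that $\psi_q$ satisfies \eqref{small} and that $\|f_q\|_0\le2^{-q}$.

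If this holds up to the index $q$, then $\|\psi_{q+1}\|_0\le2$. By \eqref{en2},
\begin{equation}\label{high}
\cN_{s_0}[\psi_{q+1}]\le C\lam^{-C}e^\Phi\big(2+\|\cR\|_{s_0-1}\big)\le e^{\Phi/2}
\end{equation}
for $T$ small, independently of $q$. Applying \eqref{en2} to $d_q$ with $j=1$, we get
\[
\cN_0[f_{q+1}]\le\lam^{-C}\cN_{s_0}[\psi_{q+1}]\,\cN_1[d_q]\le C\lam^{-C}e^{3\Phi/2}\|f_q\|_0 .
\]
Hence $\|f_{q+1}\|_0\le\frac12\|f_q\|_0$ for $T$ small, which closes the induction.

The sequence $\psi_q$ therefore converges in $\|\cdot\|_0$, and by interpolation in $C^2_{\rm loc}$. By \eqref{Pxi}, its limit $\psi$ satisfies $\cE(\phi_a+\psi)=0$.

For each $s$, the argument of \eqref{high} shows by induction on $q$ that $\cN_s[\psi_q]\le e^{\Phi/2}$ on an interval $(0,T_s']$ independent of $q$. The same bound holds for $\psi$. By persistence of regularity, $\psi$ is smooth on all of $(0,T]$, and all its derivatives are $O(\lam^l)$ for every $l$. Since $\psi$ is supported in $\{\rho\le3t\}$, it extends smoothly by zero to the slice $t=0$ of $\cW$, and it belongs to $S^\infty$.
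\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Propositions~\ref{formal} and~\ref{exact} give a smooth solution $x=x_0+\phi$ on $\cW$ near the origin, with $\phi\in S^{3-\kappa,\kappa}$. This implies \eqref{mainest}, and hence (2) and (3). By \eqref{x0}, $Dx\to0$ as $|t|+\rho\to0$, so the trace is time-like and the normal velocity tends to zero. If $X_\pm$ and $\sigma$ are embeddings, $\lam M_\pm$ has a tubular neighborhood of width $c\rho$. Since $\phi=o(\rho)$ and $\nabla\phi=o(1)$, the slices are embedded near the origin.

It remains to close up the slices. Fix a small ball $B_{r_1}$. For small $|t|$, the slices cross $\partial B_{r_1}$ transversally. Take the part in $\overline B_{r_1}$ of the slice at a very small time $t_1>0$, move it slightly off the origin, and invert it in $\partial B_{r_1}$. After an adjustment in a collar, we obtain a compact manifold outside $B_{r_1}$ which smoothly continues the slice $t=0$. It is embedded if the slices are. Extend the normal velocity to it by a cutoff.

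These data are smooth away from the origin. The local theory solves the equation outside $B_{r_1/4}$ for a short time in both directions. By finite speed of propagation, this solution agrees with $x$ in $B_{3r_1/4}\setminus B_{r_1/2}$. Gluing the two and decreasing $T$ completes the proof.
\end{proof}

\section{Embedded membranes}\label{embedded}
We now prove Theorem~\ref{membranes}. The surfaces $M_\pm$ are embedded and have three horizontal ends \cite{HM}. We place them symmetrically with respect to the reflection $x_2\mapsto-x_2$, and let $G$ be the group generated by this reflection. By \cite{Sc}, the $j$-th end is the graph of
\[
a_j^\pm\log y+b_j^\pm+\cA^{-1},\qquad a_1^\pm<a_2^\pm=0<a_3^\pm .
\]
We take $\alpha=1/2$ and denote by $\nn$ the upward unit normal on the ends. We drop the indices when no confusion is possible.

By the theorems of Nayatani \cite{Na} and Morabito \cite{Mo}, the bounded Jacobi fields form a space of dimension four. It is therefore spanned by the three translations and the rotation about the vertical axis. The invariant ones are the combinations of $e_1^\perp$ and $e_3^\perp$, and on a catenoidal end no nonzero combination is $o(1/y)$. The exceptional numbers are the integers. Hence every non-integer $\beta>1$ is good.

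\smallskip\noindent\emph{Step 1: an explicit leading term.} On each end,
\[
X^\perp\in(a\log y+b-a)\nn+\cA^{-1/2},\qquad\nabla^\perp_{X^\top}X^\perp\in a\nn+\cA^{-1/2}.
\]
Using $L_{3/2}^{-1}$ for the remainders, we can choose the solutions of \eqref{U} in the form
\[
U_1\in\tfrac14\zeta y^2(a\log y+b-2a)\nn+\cA^{3/2},\qquad U_2\in-\tfrac14\zeta ay^2\nn+\cA^{3/2}.
\]
For $\pm t>0$, put $A_j=a_j^\pm\lam$ and $B_j=\lam(b_j^\pm-a_j^\pm\log\lam)$. These are smooth functions of $t\in\R$. Then \eqref{phi0} becomes
\[
\phi_0\in\zeta p\,\nn+S^{3/2,3/2},\qquad p=\tfrac14r^2\big(\ddot A(\log r-1)+\ddot B\big).
\]
Consider Poisson's classical solution of the radial wave equation $h_{tt}=h_{rr}+h_r/r$,
\[
h_j(t,r)=\frac1\pi\int_0^\pi\Big(A_j(t+r\cos\vartheta)\log(4r\sin^2\vartheta)+B_j(t+r\cos\vartheta)\Big)d\vartheta .
\]
Expand $A$ and $B$ at $t$, and use $\log(4\sin^2\vartheta)=-2\sum_{l\ge1}l^{-1}\cos2l\vartheta$. This gives
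\[
h=A\log r+B+p+w,\qquad \zeta w\in S^{4,1};
\]
the logarithms are absorbed by \eqref{elem}. Since $\Delta p=\ddot A\log r+\ddot B$, the wave equation for $h$ reads $p_{tt}+w_{tt}-\Delta w=0$.

Let $\phi_1=\phi_0+\zeta w\,\nn\in S^{2,1}$. As in Proposition~\ref{linstep},
\[
\cE(0)+\cP\phi_1=\Pi D^2\phi_0+\cP(\zeta w\,\nn)\in\zeta(p_{tt}+w_{tt}-\Delta w)\nn+S^{3/2,3/2}=S^{3/2,3/2}.
\]
By Lemma~\ref{nonlin}, $\cE(\phi_1)\in S^{0,3/2}$. Apply Proposition~\ref{formal} with $\beta=7/4$ and $\delta=3/2$. Since $S^{7/4,3/2}\subset S^{3,1/4}$, condition \eqref{phia} holds. Proposition~\ref{exact} gives an exact solution $\phi\in S^{2,1}$ with
\begin{equation}\label{lead}
\phi\in\zeta(h-A\log r-B)\nn+S^{3/2,3/2}.
\end{equation}

\smallskip\noindent\emph{Step 2: separation of the sheets.} For $\rho\le3\lam^{1/2}$ we have $\phi=o(\lam)$ and $\nabla\phi=o(1)$. Since $M$ has a tubular neighborhood of uniform width, this part of the slice is embedded.

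Now let $r\ge\lam^{1/2}$; this includes the slice $t=0$. Here $\nn=e_3+O(\lam/r)$. By \eqref{lead}, the $j$-th sheet is the graph of a function $h_j+O(\Lambda^{4/3})$. With $s=t+r\cos\vartheta$,
\[
h_{j+1}-h_j=\frac1\pi\int_0^\pi\lam(s)\Big(\tilde a\log\frac{4r\sin^2\vartheta}{\lam(s)}+\tilde b\Big)d\vartheta ,
\]
where $\tilde a>0$ and $\tilde b$ depend only on $j$ and the sign of $s$.

We have $\lam(s)\le\Lambda$, and the proof of \eqref{elem} gives $r\ge\Lambda^{2/3}$ near the origin. So the bracket is at least $1$ where $\sin\vartheta\ge\Lambda^{1/8}$. The other angles contribute at least $-C\Lambda^{9/8}|\log\Lambda|$. On a fixed interval of angles close to $0$ or to $\pi$, $|s|$ is close to $|t|+r$ in ratio, and $\lam(s)\ge\Lambda^{11/10}$. Therefore
\[
h_{j+1}-h_j\ge c\Lambda^{11/10}\gg\Lambda^{4/3},
\]
and the three sheets are disjoint.

The slices are thus embedded in a small ball, apart from the origin at $t=0$. The slice $t=0$ meets the boundary of this ball in three disjoint curves close to the equator. We cap them off by three disjoint discs outside the ball and conclude as in the proof of Theorem~\ref{main}. For $\pm t>0$, the resulting closed surface has genus $g_\pm$. \qed

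\appendix
\section{Derivation of the equation}\label{deriv}
Take local coordinates $(t,z)$ in which $D$ is the coordinate field of $t$. The metric induced by $\Psi=(t,x)$ is
\[
g=-(1-|\mathsf v|^2)dt^2+h_{ij}(dz^i+\mathsf s^idt)(dz^j+\mathsf s^jdt).
\]
It is Lorentzian when $|\mathsf v|<1$. The mean curvature vanishes if and only if $g^{ab}\partial_a\partial_b\Psi$ is tangent to $\Psi$. This vector has zero time component. It is therefore tangent if and only if $g^{ab}\partial_a\partial_bx$ lies in the span of the $\partial_ix$, that is, if and only if $\pi(g^{ab}\partial_a\partial_bx)=0$.

Inverting $g$ and multiplying by $-(1-|\mathsf v|^2)$ gives \eqref{eq}. Christoffel symbols play no role, because $\pi\partial_ix=0$. A change of the coordinates $z$, even one depending on $t$, leaves $\mathsf v$ unchanged and modifies $g^{ab}\partial_a\partial_b\Psi$ by a tangent vector. So $\cE$ does not depend on the choice of $D$.

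\section{Study of the linearized operator on the examples}
We prove Corollary~\ref{examples}. Except in (c), the group $G$ is trivial. By elliptic estimates, a Jacobi field which is $O(\varrho^b)$ belongs to $\cA^b$.

\smallskip\noindent(a) Let $u\nn$ be a Jacobi field with $u=O(\varrho^{-n})$. Then $|u|$ has zero second variation. By stability, it is also a solution. If $u$ is nonzero on some component, then $|u|$ is positive and superharmonic there. But $\varrho^{1-n}$ is subharmonic for large $\varrho$, so the maximum principle gives $|u|\ge c\varrho^{1-n}$, a contradiction.

By Hardt and Simon \cite[\S\S1--2]{HS}, each side of a regular area-minimizing hypercone contains a smooth area-minimizing hypersurface. It is a graph over the cone at infinity, with height decaying like a negative power of $y$. We take these two hypersurfaces as $M_\pm$.

\smallskip\noindent(b) Such a surface is a conformal immersion $X:\C\to\R^N$ with polynomial components \cite{Os}, of degree $d$ say. It is asymptotic to a $d$-fold plane, and $\varrho\simeq|z|^d$. Let $J=O(\varrho^{-2})$ be a Jacobi field. The variation of the conformal structure induced by $J$ is a smooth Beltrami coefficient of size $O(|A||J|)=O(|z|^{-3})$. Its Cauchy transform provides a bounded vector field $V$ such that $Y=J+dX(V)$ preserves the conformal structure to first order.

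The variation $Y$ also preserves minimality to first order, so it is harmonic in $z$. Having polynomial growth, it is a polynomial. Hence
\[
J\wedge\partial_1X\wedge\partial_2X=Y\wedge\partial_1X\wedge\partial_2X
\]
is a polynomial. It is $O(|z|^{-2})$, so it vanishes, and $J=0$.

A conformal minimal immersion of a disc into $\R^3$ has the form $\operatorname{Re}\int(s_1^2-s_2^2,\,i(s_1^2+s_2^2),\,2s_1s_2)\,dz$, where $s_1,s_2$ are holomorphic and have no common zero. Approximating them by coprime polynomials proves the density statement.

\smallskip\noindent(c) Alencar's hypersurface \cite{Al} is $\{|x''|=Q(|x'|)\}\subset\R^2\times\R^2$, where $Q''=(1+Q'^2)(1/Q-Q'/r)$ and $Q/r\to1$. We take $G=O(2)\times O(2)$. Its Morse index is infinite because the cone is unstable.

The graph of Ding and Yuan \cite{DY} (see also \cite{XYZ}) is that of $z\mapsto f(|z|)\mathcal H(z/|z|)$, where $\mathcal H:\mathbb S^3\to\mathbb S^2$ is the Hopf map and
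\[
\frac{f''}{1+f'^2}+\frac{f'}r+\frac{2(rf'-4f)}{r^2+4f^2}=0,\qquad\frac fr\to\frac{\sqrt5}2 .
\]
We take $G=U(2)$.

In both cases, the invariant Jacobi fields solve the linearization of the ordinary differential equation. The exponents of the linearization at the cone are the roots of $\gamma^2+\gamma+2$ in the first case and of $4\gamma^2+8\gamma+3$ in the second. Their real parts lie in $[-3/2,-1/2]$. In the variable $\log r$, the cone is therefore a hyperbolic sink, which gives \eqref{AC}. Moreover, no nonzero solution of the linearized equation is $O(r^{-2})$, which gives (H).

In the second case, the slices are $C^1$-small perturbations of uniformly Lipschitz graphs, with small velocity, so they are graphs over a fixed ball. Instead of closing them up, cut off the Cauchy data at $t=0$ outside a smaller ball and use the local theory as in the proof of Theorem~\ref{main}. This gives the solution $u$.

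\smallskip\noindent(d) The hypersurface is asymptotic to $\{F=0\}$, and $|dF|\simeq\varrho^{d-1}$ on it. By the second variation formula for complex submanifolds \cite[\S3.5]{Si}, a Jacobi field $J=O(\varrho^{-n-1/2})$ is holomorphic. Then $dF(J)$ is a holomorphic function which is $O(\varrho^{d-n-3/2})$. If $d\le n+1$, it tends to zero at infinity, so it vanishes by the maximum principle. Hence $J=0$.

\section{Optimality of the exponent}
We prove Proposition~\ref{sharp}. Suppose that $\cE(\phi)=0$ with $\phi\in S^{3-\kappa,\kappa}$. By \eqref{trade}, we may assume that $\kappa\le\alpha$. Let $R=\lam^{-1/2}$. Lemma~\ref{nonlin} and \eqref{elem} show that, for $\varrho\le2R$,
\[
\cE(0)+\cL\phi=O(\lam^{1+\kappa-\eps}\varrho^{1-\kappa}),\qquad\phi=O(\lam^{3-\eps}\varrho^{3-\kappa}).
\]
Multiply the first relation by $\chi(\varrho/R)X^\perp$ and integrate over $M$. Since $X^\perp\in\cA^{-n-1}$, the right-hand side gives $O(\lam^{1+\kappa-\eps})$. Since $LX^\perp=0$, the term $\cL\phi$ gives only a commutator supported in $R\le\varrho\le2R$, of size $O(\lam^{1-\eps}R^{-\kappa})$. Both are $o(\lam)$ for small $\eps$.

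On the other hand, $\dv X^\top=n$, so by \eqref{E0} the term $\cE(0)$ gives
\[
\Big(\ddot\lam+\frac n2\lam\omega^2+o(\lam\omega^2)\Big)\int_M|X^\perp|^2=\Big(1+\frac n2+o(1)\Big)\lam\omega^2\int_M|X^\perp|^2 .
\]
This is a contradiction. For $\{F=1\}$, Euler's identity gives $|X^\perp|=d/|\partial F|\simeq\varrho^{1-d}$, which is $O(\varrho^{-n-1})$ when $d\ge n+2$. Together with Corollary~\ref{examples}(d), this proves the last assertion. \qed

\end{document}
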